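\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corA}{Corollary A'}
\newtheorem*{corB}{Corollary B'}

\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{rem*}{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spc}{sp}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Boundaries of bounded type Siegel discs]{Regularity and dimension of the boundaries of bounded type Siegel discs}
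\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a Siegel disc of bounded type is a quasidisc, assuming only that the map is holomorphic near its closure. Consequently, the boundary of every bounded Siegel disc of bounded type of an entire map has Hausdorff dimension strictly between $1$ and $2$. For entire maps with finitely many singular values we also describe how such a disc can fail to be bounded. In the exponential family, an invariant Siegel disc of bounded type has infinite area, and both the singular value and infinity are accessible from it.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let
\[
f: V \to \C
\]
be a holomorphic map on an open set $V\subset\C$. Let $\Delta$ be a Siegel disc of $f$, that is, a maximal domain on which $f$ is conformally conjugate to an irrational rotation $z\mapsto e^{2\pi i\theta}z$ of the unit disc. A Siegel disc of period $p$ is regarded as a Siegel disc of $f^p$. We say that $\theta$ and $\Delta$ are of bounded type if the continued fraction coefficients of $\theta$ are bounded. Our subject is the shape and the Hausdorff dimension $\dim_H$ of $\bd\Delta$, mainly with transcendental entire maps in mind.

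For attracting basins, Bara\'nski, Karpi\'nska and Zdunik \cite{BKZ} showed that if $\lambda e^z$ has an attracting cycle of period greater than $1$, then the boundary of each component of the basin has dimension strictly between $1$ and $2$. The lower bound is now known much more generally, in particular for bounded immediate basins of arbitrary transcendental entire maps \cite{BKMPZ}. It comes from expanding repellers inside the boundary, and this tool is not available for Siegel discs. Indeed, $\bd\Delta$ can be a smooth curve \cite{ABC}. It can also be a pseudo-circle, even when $f$ is holomorphic near $\overline\Delta$ \cite{Ch}.

For discs of bounded type one expects $\bd\Delta$ to be a quasicircle. This was proved by Douady, Ghys, Herman and \'Swi\c{a}tek for quadratic polynomials (see \cite{Do}), by Zakeri \cite{Za1} for cubic ones, by Shishikura (unpublished) for all polynomials, and by Zhang \cite{Zh2} for all rational maps. For transcendental maps it is known in particular families \cite{Ge,Zh1,KZ,Za2,CE,YZZ}. These proofs compare $f$ with a model that is symmetric about the unit circle, and they depend on the global covering structure of $f$. For a general map holomorphic near $\overline\Delta$, Graczyk and \'Swi\c{a}tek \cite{GS} proved that $\bd\Delta$ contains a critical point. To our knowledge, it has remained open whether $\bd\Delta$ must even be a Jordan curve. Our main result shows that no global assumption is needed.

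\begin{thmA}
Let $\Delta$ be a Siegel disc of bounded type of a holomorphic map $f:V\to\C$. If $\overline\Delta$ is a compact subset of $V$, then $\bd\Delta$ is a quasicircle. Moreover, $\dim_H(\bd\Delta)$ is at most a constant smaller than $2$, which depends only on $\theta$ and on the number of critical points in $\bd\Delta$, counted with multiplicity.
\end{thmA}

Together with \cite{GS} and a theorem of Graczyk and Jones \cite{GJ}, this gives the counterpart of the estimate from \cite{BKZ}.

\begin{corA}
If $\Delta$ is a bounded Siegel disc of bounded type of a non-linear entire map, then $\Delta$ is a quasidisc and
\[
1<\dim_H(\bd\Delta)<2.
\]
\end{corA}

\begin{rem*}
The proof also shows that both boundary components of a bounded invariant Herman ring of bounded type of a meromorphic map are quasicircles (see Section~\ref{sec:concl}).
\end{rem*}

It is natural to ask when $\Delta$ is bounded. Call a singular value of an entire map \emph{wild} if it is an asymptotic value, or if the local degrees at its preimages are unbounded. The next theorem says that an unbounded disc must be thick near a wild value or near $\infty$.

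\begin{thmB}
Let $f$ be a transcendental entire map with finitely many singular values, and let $\Delta$ be an unbounded Siegel disc of bounded type of $f$. Then there are $c>0$ and points $z_n\in\Delta$ such that one of the following holds:
\begin{itemize}
\item $z_n$ tends to a wild singular value $v\in\bd\Delta$, and $\dist(z_n,\bd\Delta)\ge c|z_n-v|$;
\item $z_n\to\infty$, and $\dist(z_n,\bd\Delta)\ge c|z_n|$.
\end{itemize}
\end{thmB}

The second alternative is often easy to exclude. The following corollary covers all trigonometric polynomials, as well as the discs centred at $0$ of the maps $Pe^Q$ studied in \cite{Za2}.

\begin{corB}
Suppose that $f(z)=R(e^z)$ for a non-constant Laurent polynomial $R$, or that $f'=Pe^Q$ for polynomials $P\ne0$ and $Q$ with $\deg Q\geq 1$. Let $\Delta$ be a Siegel disc of bounded type and period $p$. If $\bd\Delta$ contains no finite asymptotic value of $f^p$, then $\Delta$ is a bounded quasidisc.
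\end{corB}

The first alternative does occur. A Siegel disc of bounded type of an exponential map is unbounded \cite{He}. In the invariant case its boundary contains the singular value \cite{Re}. We are not aware of any rotation number for which the singular value or $\infty$ was known to be accessible from such a disc (compare \cite{BD}).

\begin{thmC}
Let $\Delta$ be an invariant Siegel disc of bounded type of $f(z)=\lambda e^z$. Then there are $c>0$ and a curve along which $\Re z\to-\infty$, whose $c$-neighbourhood lies in $\Delta$. In particular, $\Delta$ has infinite area, and both $0$ and $\infty$ are accessible from $\Delta$.
\end{thmC}

We do not obtain dimension estimates for these unbounded discs.

Our proofs give uniform bounds for the invariant curves inside $\Delta$. The idea of studying these curves and making the dynamics symmetric about them is due to Shishikura, and is used in \cite{Za2,Zh2}. Pulling back a shortest interval is the argument of \'Swi\c{a}tek \cite{Sw} and Herman. Conformal widths of arcs of a Siegel boundary are central in the work of Dudko and Lyubich \cite{DL}. There are two new steps. We replace the global model by a conformal structure that is symmetric only near the curve, and we find this structure by Schauder's theorem. We also show that the loss caused by the edge of the domain of $f$ is of second order, so that it does not enter the final constants.

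Section~\ref{sec:curves} fixes a setting common to the three theorems. In Section~\ref{sec:pull} we pull back arcs of an invariant curve and obtain a bound on its welding. The symmetric structure is constructed in Section~\ref{sec:sym}, which leads to a dichotomy (Proposition~\ref{prop:dich}). Section~\ref{sec:access} deals with accessibility, and the theorems are deduced in Section~\ref{sec:concl}.

\section{Invariant curves and conformal structures}\label{sec:curves}

Write $\D(a,R)$ for an open disc, $|J|$ for the length of an interval, and $\|x\|=\dist(x,\Z)$. Since $\theta$ is of bounded type, there is an integer $b\ge2$ such that, for all $j\ge1$ and $s\in(0,1]$,
\begin{gather}
\|j\theta\|\ge 1/(bj),\label{eq:sep}\\
\text{every point of $\R/\Z$ is within $s$ of some $k\theta$ with } 0\le k\le b/s,\label{eq:dense}\\
s/b\le\|q\theta\|\le s/2\quad\text{for some integer } 1\le q\le b/s.\label{eq:return}
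\end{gather}

Until the end of Section~\ref{sec:access}, $f:V\to\widehat\C$ is a holomorphic, nowhere locally constant map on an open subset of the Riemann sphere. We are given $0<H\le1$ and a holomorphic map $\Phi:\{0<\Im\zeta<H\}\to V$ such that
\[
f(\Phi(\zeta))=\Phi(\zeta+\theta),\qquad \Phi(\zeta)=\Phi(\zeta')\iff\zeta-\zeta'\in\Z.
\]
For $0<y<H$ let
\[
\Gamma_y=\Phi(\R+iy).
\]
This is an analytic Jordan curve, which $f$ maps homeomorphically onto itself. Let $\Omega_y$ be the component of $\widehat\C\setminus\Gamma_y$ containing $\Phi(\{0<\Im\zeta<y\})$. Let $\Gamma_0$ be the set of limit points of $\Phi(\zeta)$ as $\Im\zeta\to0$. We make two assumptions.

\begin{enumerate}
\item[(H1)] All the domains $\Omega_y$ lie in one bounded subset of $\C$. They have a common point $p_0$ at positive distance from the image of $\Phi$.
\item[(H2)] There are finite sets $S'\subset S\subset\C$ and numbers $\eta>0$, $d\ge1$ with the following property. Let $D\subset\C\setminus S'$ be a simply connected domain with $\diam D\le\eta$, and let $D'$ be a component of $f^{-1}(D)$ that meets the image of $\Phi$. Then $f:D'\to D$ is proper of degree at most $d$, and it is conformal if $D\cap S=\emptyset$.
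\end{enumerate}

For a Siegel disc, (H1) is arranged by moving its centre to $\infty$. In Theorem~A the set $S'$ will be empty; we put $\dist(z,\emptyset)=\infty$.

For $\Im\zeta\le H/2$, the map $\Phi$ is univalent on $\D(\zeta,\Im\zeta)$. Set
\[
r(\zeta)=|\Phi'(\zeta)|\,\Im\zeta .
\]
By the Koebe theorems, the image of this disc contains $\D(\Phi(\zeta),r(\zeta)/4)$, and $r(\zeta)$ is comparable to $|\Phi(\zeta+\frac i2\Im\zeta)-\Phi(\zeta)|$. If two such points $\zeta,\zeta'$ are at bounded hyperbolic distance in the upper half-plane, then $r(\zeta')$ and $|\Phi(\zeta')-\Phi(\zeta)|$ are bounded by a constant times $r(\zeta)$. The image of $\Phi$ has finite area, so
\begin{equation}\label{eq:r0}
r(\zeta)\to0\quad\text{uniformly as }\Im\zeta\to0.
\end{equation}

We shall use the local quasisymmetry of quasiconformal maps \cite[Chapter~3]{AIM}. If $g:\D(a,R)\to\C$ is a $K$-quasiconformal embedding and $z_0,z_1,z_2\in\overline{\D(a,R/2)}$ are distinct, then
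\begin{equation}\label{eq:qs}
\frac{|g(z_1)-g(z_0)|}{|g(z_2)-g(z_0)|}\le\alpha_K\left(\frac{|z_1-z_0|}{|z_2-z_0|}\right).
\end{equation}
Here $\alpha_K$ is an increasing function, depending only on $K$, with $\alpha_K(0+)=0$.

Suppose that $y+\tau\le H/2$ and that $\tilde\Phi$ is a $K$-quasiconformal embedding of $\{|\Im\zeta-y|<\tau\}/\Z$ into $\C$, equal to $\Phi$ for $\Im\zeta\ge y$. Apply \eqref{eq:qs} with $a=x+iy$, $z_0=a+i\tau/2$ and $z_2=a+i\tau/4$, and then the Koebe theorem. This gives
\begin{equation}\label{eq:diam}
\diam\tilde\Phi\big(\overline{\D(x+iy,\tau/2)}\big)\le C_K\,r(x+iy+i\tau/2)\qquad(x\in\R),
\end{equation}
where $C_K$ depends only on $K$.

\begin{defn*}
A measurable conformal structure $\sigma$ on $\widehat\C$ with bounded dilatation is \emph{admissible at height $y$} if it is standard on $\Phi(\{0<\Im\zeta<y\})$ and $f^*\sigma=\sigma$ almost everywhere on $V\cap\Omega_y$.
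\end{defn*}

The standard structure is admissible at every height. Note that no invariance is required outside $\Omega_y$.

Fix $y$ and an admissible $\sigma$ with dilatation at most $K$. For an interval $J\subset\R$ with $|J|<1$, let $\hat J=\Phi(J+iy)$. Let $\omega_J(z)$ be the harmonic measure of $\hat J$ in $\Omega_y$, seen from $z$ and taken with respect to $\sigma$. Straighten $\sigma$ by a quasiconformal map fixing $\infty$, and apply Beurling's projection theorem \cite[Chapter~III]{GM} and \eqref{eq:qs}. We get
\begin{equation}\label{eq:beurling}
\omega_J(z)\le\beta_K\big(\diam\hat J/\dist(z,\hat J)\big),
\end{equation}
where $\beta_K$ is increasing, depends only on $K$, and satisfies $\beta_K(0+)=0$.

Let $\Psi:\{\Im w<0\}\to\Omega_y\setminus\{p_0\}$ be the $\sigma$-conformal universal covering with deck group $\Z$, extended continuously to $\R$ and normalized by $\Psi(0)=\Phi(iy)$. The \emph{welding} of $\sigma$ is the increasing homeomorphism $h$ of $\R$ given by
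\[
\Psi(h(x))=\Phi(x+iy),\qquad h(0)=0.
\]
Observe that $|h(J)|=\omega_J(p_0)$.

Put $L=(4/y)e^{4/y}$. Let $\HH_y$ be the set of $C^1$ functions $h$ such that $h(0)=0$, $h(x+1)=h(x)+1$, $1/L\le h'\le L$, and $h'$ is $L$-Lipschitz. This set is convex, and it is compact in the $C^1$ topology.

\begin{lem}\label{lem:H}
The welding of every structure admissible at height $y$ belongs to $\HH_y$.
\end{lem}

\begin{proof}
The structure is standard on the annulus $\Phi(\{0<\Im\zeta<y\})$, which separates $p_0$ from $\Gamma_y$. Hence $\zeta\mapsto\Psi^{-1}(\Phi(\zeta+iy))$ has a univalent branch on $\{-y<\Im\zeta<0\}$ that commutes with $\zeta\mapsto\zeta+1$ and has boundary values $h$. By reflection, $h$ is univalent on $\{|\Im\zeta|<y\}$. Thus $|h''/h'|\le4/y$ on $\R$. The bounds follow, because $h'$ has period $1$ and mean $1$.
\end{proof}

For $h\in\HH_y$ and $t>0$ define
\[
m_h(t)=\sup\left\{\left(\frac{h(x+s)-h(x)}{h(x)-h(x-s)}\right)^{\pm1}: x\in\R,\ 0<s\le t\right\}.
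\]
The quotient is a ratio of two averages of $h'$. So $m_h(t)$ is continuous in $(h,t)$, is non-decreasing in $t$, and tends to $1$ as $t\to0$.

The Beurling--Ahlfors extension of $h$ is
\[
E_h(x+it)=\frac{A_++A_-}{2}+i\,\frac{A_+-A_-}{2},\qquad A_\pm=\int_0^1h(x\pm st)\,ds.
\]
It is a homeomorphism of $\C$ that extends $h$ and commutes with complex conjugation and with translation by $1$. It is a $C^1$ diffeomorphism off $\R$, and its Beltrami coefficient $\mu_h$ at each non-real point depends continuously on $h$. The classical estimate of the dilatation at $x+it$ involves only $h$ on $[x-|t|,x+|t|]$; see \cite[Chapter~IV]{Ah}. Hence this dilatation is at most a constant $k(M)$ whenever $m_h(|t|)\le M$.

Consequently, if $h$ is the welding of $\sigma$, $m_h(\tau)\le M$ and $y+\tau\le H/2$, then
\begin{equation}\label{eq:ext}
\tilde\Phi(\zeta)=\begin{cases}\Phi(\zeta),&\Im\zeta\ge y,\\ \Psi(E_h(\zeta-iy)),&\Im\zeta\le y,\end{cases}
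\end{equation}
is a $Kk(M)$-quasiconformal embedding of $\{|\Im\zeta-y|<\tau\}/\Z$ into $\C$.

For an interval $J$ with $h(J)=[a_1,a_2]$, consider the hexagon
\[
X(J)=\big\{w:|\Im w|<\min\big(\Re w-a_1,\ a_2-\Re w,\ (a_2-a_1)/4\big)\big\}.
\]

\begin{lem}\label{lem:hex}
If $E_h(x+it)\in X(J)$, then $x\in J$ and $|t|<2|J|$.
\end{lem}

\begin{proof}
By symmetry we may assume $t\ge0$. Then $a_1<A_-\le h(x)\le A_+<a_2$, so $x\in J$. If $t\ge2|J|$, then $A_+\ge(h(x)+a_2)/2$ and $A_-\le(h(x)+a_1)/2$. This gives $\Im E_h(x+it)\ge(a_2-a_1)/4$, a contradiction.
\end{proof}

\section{Pulling back arcs}\label{sec:pull}

Let $\sigma$ be admissible at height $y$, with dilatation at most $K$ and welding $h$. We distinguish two kinds of intervals; an interval may be of both kinds.

\begin{defn*}
An interval $J$ is \emph{regular} if $\omega_J\le1/2$ on $S\cap\Omega_y$. It is \emph{symmetric} if the restriction of $\Psi$ to $X(J)\cap\{\Im w\le0\}$ extends to a $\sigma$-conformal homeomorphism of $X(J)$ onto a domain $D\subset\C$ with
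\[
\diam D\le\eta,\qquad D\cap S'=\emptyset,\qquad D\cap\Gamma_y\subset\hat J.
\]
\end{defn*}

The goal of this section is the following bound. It is essential that $M$ does not depend on $K$.

\begin{prop}\label{prop:real}
There is $M\ge1$, depending only on $b$, $d$ and $\#S$, with the following property. For every $K$ there is $\rho>0$, independent of $y$ and $\sigma$, such that if $0<\ell<1$ and every interval $J$ with $|J|\le\ell$ is regular or symmetric and satisfies $\diam\hat J\le\rho$, then
\[
m_h(6\ell)\le M.
\]
\end{prop}

Let $\EE(u)$ denote the Dirichlet integral of $u$ over $\Omega_y$ with respect to $\sigma$. Let $I$ be a compact interval in the interior of $J$. Define $W(I,J)$ as the infimum of $\EE(u)$ over Sobolev functions $u$ that are continuous on $\overline{\Omega_y}$, equal to $1$ on $\hat I$, and equal to $0$ on $\Gamma_y\setminus\hat J$. The extremal function is the real part of a $\sigma$-conformal map of $\Omega_y$ onto the rectangle $(0,1)\times(0,W(I,J))$.

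Let $J^-,J^+$ be the components of $J\setminus I$, and put
\[
\spc(I,J)=\frac{\min(|h(J^-)|,|h(J^+)|)}{|h(I)|}.
\]
The modulus $W(I,J)$ is an increasing function of the cross-ratio of four points of the unit circle, and it tends to $\infty$ with this cross-ratio. If $|h(J)|\le1/2$, the cross-ratio is comparable to
\[
\frac{|h(I)||h(J)|}{|h(J^-)||h(J^+)|}.
\]
In that case an upper bound for $W(I,J)$ gives a positive lower bound for $\spc(I,J)$, and conversely. These bounds involve no other data.

We estimate $W(I-\theta,J-\theta)$ separately for the two kinds of intervals.

\begin{lem}\label{lem:reg}
Suppose that $\hat J\subset\D(a,\eta/4)$ and that $\omega_J\le\eps$ on $S\cap\Omega_y$, where $0\le\eps\le1/2$. Then
\[
W(I-\theta,J-\theta)\le e^{4\eps}\left(W(I,J)+\frac{16K}{\eta^2}\int_{\Omega_y\setminus\D(a,\eta/4)}\omega_J^2\,dA\right),
\]
where $dA$ is Euclidean area.
\end{lem}

\begin{proof}
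Let $u$ be the extremal function for $(I,J)$. By the maximum principle, $0\le u\le\omega_J$. Take a $(4/\eta)$-Lipschitz function $0\le\varphi\le1$ that equals $1$ on $\D(a,\eta/4)$ and vanishes outside $\D(a,\eta/2)$. In $\sigma$-conformal coordinates,
\[
|\nabla(\varphi u)|^2=|\nabla u|^2+\nabla u\cdot\nabla\big((\varphi^2-1)u\big)+u^2|\nabla\varphi|^2.
\]
The middle term integrates to zero, since $u$ is harmonic and $(\varphi^2-1)u$ vanishes on $\Gamma_y$. Passing from $\sigma$ to the standard structure in the last term costs a factor of at most $K$. Therefore
\begin{equation}\label{eq:cut}
\EE(\varphi u)\le W(I,J)+\frac{16K}{\eta^2}\int_{\Omega_y\setminus\D(a,\eta/4)}\omega_J^2\,dA.
\end{equation}

The set $\{z\in\Omega_y:u(z)>\eps\}$ corresponds to a subrectangle, so it is simply connected. It does not meet $S$. The points of $\Gamma_y$ where $u>\eps$ form a single open arc $\gamma$, with $\hat I\subset\gamma\subset\hat J$. Let $U$ be the component of
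\[
\{z\in\Omega_y:u(z)>\eps\}\cap\D(a,\eta/2)
\]
that contains a one-sided neighbourhood of $\gamma$. Being a component of the intersection of two simply connected domains, $U$ is simply connected.

By (H2), there is a univalent branch $g$ of $f^{-1}$ on $U$ that agrees with $\Phi(\zeta)\mapsto\Phi(\zeta-\theta)$ along $\gamma$. The domain $g(U)$ meets $\Omega_y$, and it avoids $\Gamma_y$ because $f(\Gamma_y)=\Gamma_y$. Hence $g(U)\subset V\cap\Omega_y$, and $g$ is $\sigma$-conformal. It extends to a homeomorphism of $U\cup\gamma$ onto a relatively open subset of $\overline{\Omega_y}$.

Put $w=\max(\varphi u-\eps,0)/(1-\eps)$. For every $c>0$, the part of $U\cup\gamma$ where $w\ge c$ is compact. So the function equal to $w\circ f$ on $g(U\cup\gamma)$ and to $0$ elsewhere is continuous on $\overline{\Omega_y}$. It is a competitor for $W(I-\theta,J-\theta)$, and its Dirichlet integral is at most $(1-\eps)^{-2}\EE(\varphi u)$. Now use \eqref{eq:cut} and the inequality $(1-\eps)^{-2}\le e^{4\eps}$.
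\end{proof}

\begin{lem}\label{lem:sym}
If $J$ is symmetric and $\spc(I,J)\ge s$, where $0<s\le1$, then
\[
W(I-\theta,J-\theta)\le d\,(8/s+\pi).
\]
\end{lem}

\begin{proof}
Let $t=s|h(I)|/4$. The function $z\mapsto\max(1-\dist(z,h(I))/t,0)$ has compact support in $X(J)$, and its Dirichlet integral is $8/s+\pi$. Transfer it by the extension of $\Psi$ to a function $w$ on the domain $D$ from the definition of a symmetric interval.

Let $D'$ be the component of $f^{-1}(D)$ containing the arc $\Phi(I-\theta+iy)$. By (H2), $f:D'\to D$ is proper of degree at most $d$. Hence $w\circ f$, extended by zero outside $D'$, is continuous. If $z\in D'\cap\Gamma_y$, then $f(z)\in\hat J$, so $z\in\Phi(J-\theta+iy)$. Thus this function is a competitor for $W(I-\theta,J-\theta)$. Since $f^*\sigma=\sigma$ on $D'\cap\Omega_y$, its Dirichlet integral over $\Omega_y$ is at most $d(8/s+\pi)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:real}]
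Put $n=8b^3$, and let $A$ be an upper bound for the areas of the domains $\Omega_y$. Using (H1) and \eqref{eq:beurling}, choose $\rho<\eta/8$ so small that $\diam\hat J\le\rho$ implies $|h(J)|=\omega_J(p_0)\le1/2$, and that
\begin{equation}\label{eq:rho}
16K\eta^{-2}\,nA\,\beta_K(8\rho/\eta)\le1.
\end{equation}

Fix $0<s\le2\ell/3$. Take $q$ as in \eqref{eq:return}, and let $t=\|q\theta\|$. Choose $x_0$ minimizing $h(x+t)-h(x)$, and set
\[
I_j=[x_0,x_0+t]-j\theta,\qquad J_j=[x_0-t,x_0+2t]-j\theta,\qquad 0\le j\le5b^2/s.
\]
Then $|J_j|=3t\le\ell$. Also $\spc(I_0,J_0)\ge1$, so $W(I_0,J_0)$ is bounded by an absolute constant. By \eqref{eq:sep}, the points $j\theta$ in this range are $s/(5b^3)$-separated modulo $1$. So every point of $\R/\Z$ lies in at most $n$ of the intervals $J_j$, and
\begin{equation}\label{eq:mult}
\sum_j\omega_{J_j}\le n\quad\text{on }\Omega_y.
\end{equation}

Let $\eps_j$ be the maximum of $\omega_{J_j}$ over $S\cap\Omega_y$, with $\eps_j=0$ if this set is empty. By \eqref{eq:mult}, $\sum_j\eps_j\le n\,\#S$. In particular, at most $2n\,\#S$ of the intervals $J_j$ are not regular.

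For regular $J_j$ we apply Lemma~\ref{lem:reg} with a point $a_j\in\hat J_j$. Outside $\D(a_j,\eta/4)$ we have $\omega_{J_j}^2\le\beta_K(8\rho/\eta)\,\omega_{J_j}$. By \eqref{eq:rho} and \eqref{eq:mult}, the integral terms of the lemma add up to at most $1$. Thus a run of consecutive regular steps turns a bound $W$ into the bound $e^{4n\#S}(W+1)$.

Every other $J_j$ is symmetric. At such a step, Lemma~\ref{lem:sym} bounds $W(I_{j+1},J_{j+1})$ in terms of $W(I_j,J_j)$ and $d$ alone. The number of these steps is bounded, so all the moduli $W(I_j,J_j)$ are bounded in terms of $b$, $d$ and $\#S$. Hence
\begin{equation}\label{eq:space}
\spc(I_j,J_j)\ge c\quad\text{for all }j,
\end{equation}
where $c\in(0,1]$ depends only on $b$, $d$ and $\#S$.

Now let $x\in\R$. We treat the case $q\theta\equiv-t\pmod1$; the other case follows by exchanging left and right. By \eqref{eq:dense}, there is $0\le j_0\le b/s$ such that, modulo $1$, the left endpoint of $I_{j_0}$ lies in $[x-3s,x-s]$. After integer translations, the intervals
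\[
I_{j_0+kq},\qquad 0\le k\le4b,
\]
are adjacent and cover $[x-s,x+s]$, because $t\ge s/b$. Their indices do not exceed $5b^2/s$. By \eqref{eq:space}, the images under $h$ of two neighbouring ones have lengths in ratio at most $1/c$. Since $s\ge2t$, each of $[x-s,x]$ and $[x,x+s]$ contains one of them. It follows that
\[
m_h(2\ell/3)\le M_1:=(4b+1)c^{-4b}.
\]
Dividing intervals into nine equal parts, we obtain $m_h(6\ell)\le M_1^9$. Take $M=M_1^9$.
\end{proof}

\section{A symmetric conformal structure}\label{sec:sym}

This section establishes the following alternative.

\begin{prop}\label{prop:dich}
There are constants $K_0$ and $C_0$, depending only on $b$, $d$ and $\#S$, such that at least one of the following holds.
\begin{enumerate}
\item[(a)] For some $\delta>0$, the restriction of $\Phi$ to $\{0<\Im\zeta<\delta\}$ extends to a $K_0$-quasiconformal embedding of $\{|\Im\zeta|<\delta\}/\Z$ into $\C$, and $\Gamma_0\cap S'=\emptyset$.
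\item[(b)] For every sufficiently small $y>0$ there is $\zeta$ with $\Im\zeta=y$ and
\[
\dist(\Phi(\zeta),S')\le C_0\,r(\zeta).
\]
\end{enumerate}
\end{prop}

To apply Proposition~\ref{prop:real}, we want the structure on the far side of $\Gamma_y$ to be the mirror image of the structure on $\Omega_y$. Admissibility forces any change on the far side to be pulled back into $\Omega_y$, and this alters the structure that was to be reflected. So we have to solve a fixed point problem.

\begin{lem}\label{lem:fixed}
There are $K_0$ and $C_1$, depending only on $b$, $d$ and $\#S$, and there is $0<\delta_0\le H/4$, with the following property. Suppose that $0<y\le\delta\le\delta_0$ and
\begin{equation}\label{eq:far}
\dist(\Phi(\zeta),S')\ge C_1r(\zeta)\quad\text{whenever }y\le\Im\zeta\le2\delta.
\end{equation}
Then there is a $K_0$-quasiconformal embedding $\tilde\Phi$ of $\{|\Im\zeta-y|<\delta\}/\Z$ into $\C$ that equals $\Phi$ for $\Im\zeta\ge y$.
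\end{lem}

\begin{proof}
We choose the constants in the following order. Take $M$ from Proposition~\ref{prop:real}, and put
\[
K=k(M+2),\qquad K_0=K^2,\qquad C_1=2C_{K_0},
\]
with $C_{K_0}$ from \eqref{eq:diam}. Let $\rho$ correspond to $K$ in Proposition~\ref{prop:real}. By \eqref{eq:r0}, we can choose $\delta_0\le H/4$ so that
\begin{equation}\label{eq:delta0}
C_1r(\zeta)\le\min(\rho,\eta)\quad\text{for }\Im\zeta\le2\delta_0.
\end{equation}
Fix a continuous function $\kappa:[1,\infty)\to[0,1]$ that equals $1$ on $[1,M+1]$ and $0$ on $[M+2,\infty)$.

To every $h\in\HH_y$ we attach a conformal structure $\sigma_h$. On the collar $\Phi(\{y<\Im\zeta<y+\delta\})$, in the coordinate $\zeta=x+iy+it$, its Beltrami coefficient is
\[
\kappa(m_h(t))\,\mu_h(x+it).
\]
On the rest of $\widehat\C\setminus\Omega_y$ it is standard. Now let $z\in\Omega_y$. If there is $j\ge1$ such that $z,\dots,f^{j-1}(z)\in V\cap\Omega_y$ and $f^j(z)\notin\Omega_y$, define $\sigma_h$ at $z$ as the pull-back by $f^j$ of the structure at $f^j(z)$. Otherwise let $\sigma_h$ be standard at $z$.

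The dilatation of $\sigma_h$ is at most $K$, and $f^*\sigma_h=\sigma_h$ almost everywhere on $V\cap\Omega_y$. Points of $\Phi(\{0<\Im\zeta<y\})$ never leave $\Omega_y$, so $\sigma_h$ is standard there. Thus $\sigma_h$ is admissible at height $y$. Let $T(h)$ be its welding. By Lemma~\ref{lem:H}, $T$ maps $\HH_y$ into itself.

If $h_j\to h$ in $\HH_y$, then $\sigma_{h_j}\to\sigma_h$ almost everywhere, with dilatations bounded by $K$. The normalized solutions of the Beltrami equation mapping $\Omega_y$ onto the unit disc then converge uniformly on $\overline{\Omega_y}$. So $T(h_j)\to T(h)$ uniformly, and hence in $C^1$ by the compactness of $\HH_y$. By Schauder's theorem, $T$ has a fixed point $h$. From now on $\sigma=\sigma_h$, and $h$ is the welding of $\sigma$.

Let $\tau$ be the largest $t\in(0,\delta]$ with $m_h(t)\le M+1$. Formula \eqref{eq:ext} defines a $K_0$-quasiconformal embedding $\tilde\Phi$ of $\{|\Im\zeta-y|<\tau\}/\Z$. It remains to show that $\tau=\delta$.

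On $E_h(\{|\Im\zeta|<\tau\})$ consider the map
\[
\tilde\Psi(w)=\tilde\Phi\big(E_h^{-1}(w)+iy\big).
\]
It equals $\Psi$ on the lower half. It is $\sigma$-conformal on the upper half too, because $\sigma$ has Beltrami coefficient $\mu_h$ on the part of the collar where $t<\tau$. Since it is continuous, it is $\sigma$-conformal throughout.

Let $|J|\le\tau/6$ and $x\in J$. By Lemma~\ref{lem:hex}, $X(J)$ lies in the domain of $\tilde\Psi$, and both $\hat J$ and $D=\tilde\Psi(X(J))$ lie in $\tilde\Phi\big(\overline{\D(x+iy,\tau/2)}\big)$. This last set contains $\Phi(\zeta)$ for $\zeta=x+iy+i\tau/2$. By \eqref{eq:diam}, its diameter is at most $C_1r(\zeta)/2$. So \eqref{eq:far} and \eqref{eq:delta0} give
\[
\diam\hat J\le\rho,\qquad\diam D\le\eta,\qquad D\cap S'=\emptyset.
\]
As $\tilde\Phi$ is injective modulo $\Z$, the map $\tilde\Psi$ is injective on $X(J)$, and $D\cap\Gamma_y\subset\hat J$. Thus $J$ is symmetric.

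Proposition~\ref{prop:real} with $\ell=\tau/6$ now yields $m_h(\tau)\le M$. Since $m_h$ is continuous, the maximality of $\tau$ forces $\tau=\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dich}]
Let $C_0$ be large, and suppose that (b) fails. Then for some $\delta\le\delta_0$ we have
\[
\dist(\Phi(x+i\delta),S')>C_0\,r(x+i\delta)\quad\text{for all }x\in\R.
\]
Let $Y$ be the set of $y\in(0,\delta]$ for which \eqref{eq:far} holds. It is an interval, closed in $(0,\delta]$. By the Koebe theorem it contains $\delta$, if $C_0$ is large enough.

Take $y\in Y$ and the embedding $\tilde\Phi$ from Lemma~\ref{lem:fixed}. The closed disc of radius $\delta/2$ about $x+iy$ contains $x+3iy/2$ and $x+iy+i\delta/2$. The latter point is at bounded hyperbolic distance from $x+i\delta$. Hence \eqref{eq:diam} and the Koebe theorem give
\[
r(x+iy)+|\Phi(x+iy)-\Phi(x+i\delta)|\le C_2\,r(x+i\delta),
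\]
where $C_2$ depends only on $K_0$. If $C_0>C_2(C_1+1)$, then
\begin{equation}\label{eq:strict}
\dist(\Phi(x+iy),S')>C_1C_2\,r(x+i\delta)\ge C_1r(x+iy)\quad\text{for all }x.
\end{equation}
By periodicity, this strict inequality persists at slightly smaller heights. Therefore $Y=(0,\delta]$.

The first inequality in \eqref{eq:strict} shows that $\Gamma_0\cap S'=\emptyset$. The embeddings $\tilde\Phi$ for $y\to0$ are $K_0$-quasiconformal, omit $\infty$, and agree with $\Phi$ on $\{y\le\Im\zeta<\delta\}$. So a subsequence converges locally uniformly on $\{|\Im\zeta|<\delta\}/\Z$ to a $K_0$-quasiconformal embedding that extends $\Phi$. This is (a).
\end{proof}

\section{Access to an asymptotic value}\label{sec:access}

The points provided by alternative (b) at different heights need not be close to one another. In the situation of the exponential family we can join them.

\begin{prop}\label{prop:access}
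Suppose that $S=S'=\{v,v'\}$, that $\Gamma_0\cap S\ne\emptyset$, and that
\begin{equation}\label{eq:thin}
r(\zeta)/|\Phi(\zeta)-v'|\to0\quad\text{uniformly as }\Im\zeta\to0.
\end{equation}
Then there are a constant $C$ and a curve along which $\Im\zeta\to0$ and
\[
|\Phi(\zeta)-v|\le C\,r(\zeta).
\]
\end{prop}

\begin{proof}
Alternative (a) of Proposition~\ref{prop:dich} is excluded. By (b) and \eqref{eq:thin}, for all small $y$ there is a point $\zeta_y$ with
\begin{equation}\label{eq:fat}
\Im\zeta_y=y,\qquad|\Phi(\zeta_y)-v|\le C_0\,r(\zeta_y).
\end{equation}
In particular $v\in\Gamma_0$, so $v\in\Omega_y$ for all $y$. In this proof $\sigma$ is the standard structure.

We claim that there is $\Lambda$ such that, for every small $y$, some interval $J$ of length $\Lambda y$ has $\omega_J(v)>1/2$. Fix a large $\Lambda$, to be specified, and suppose that this fails for some very small $y$.

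If $|J|\le\Lambda y$ and $x\in J$, then $\diam\hat J$ is at most $r(x+iy)$ times a constant depending on $\Lambda$. By \eqref{eq:r0}, \eqref{eq:beurling} and \eqref{eq:thin}, for small $y$ every such $J$ is regular and satisfies $\diam\hat J\le\rho$. Proposition~\ref{prop:real} gives $m_h(\Lambda y)\le M$. So both $E_h$ on $\{|\Im\zeta|<\Lambda y\}$ and the map $\tilde\Phi$ from \eqref{eq:ext}, with $\tau=\Lambda y$, are $k(M)$-quasiconformal.

Write $\zeta_y=x+iy$. Apply \eqref{eq:qs} to $\tilde\Phi$ with $z_0=\zeta_y$ and $z_1=\zeta_y+iy/2$. It gives a constant $\Lambda_1$, depending only on $M$ and $C_0$, such that
\[
|\tilde\Phi(\zeta)-\Phi(\zeta_y)|>C_0\,r(\zeta_y)\quad\text{for }|\zeta-\zeta_y|=\Lambda_1y,
\]
provided $\Lambda\ge2\Lambda_1$. By \eqref{eq:fat}, $v\in\tilde\Phi(\D(\zeta_y,\Lambda_1y))$. Since $v\in\Omega_y$, we have $v=\Psi(w)$ for some $w=E_h(\zeta')$ with $\Im\zeta'<0$ and $|\zeta'-x|<\Lambda_1y$.

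Choose $\Lambda\ge2\Lambda_1$ with $\alpha_{k(M)}(2\Lambda_1/\Lambda)<1$. Then \eqref{eq:qs}, applied to $E_h$, gives
\[
|w-h(x)|<|h(x\pm\Lambda y/2)-h(x)|
\]
for both signs. Thus $w$ lies in the open half-disc with diameter $h(J)$, where $J=[x-\Lambda y/2,x+\Lambda y/2]$. The harmonic measure of $h(J)$ in the lower half-plane, seen from $w$, is therefore greater than $1/2$. Hence $\omega_J(v)>1/2$. This contradiction proves the claim.

Call $x+iy$ \emph{central} if the interval $J$ of length $\Lambda y$ centred at $x$ has $\omega_J(v)>1/2$ in $\Omega_y$. The curves $\Gamma_y$ vary smoothly with $y$, so the central points form an open set. There is one at every small height. The intervals of two central points at the same height $y$ must intersect modulo $1$, so the points are within $\Lambda y$ of each other modulo $1$.

By compactness, we find heights $y_0>y_1>\dots\to0$ and real numbers $x_j$ such that the segments $x_j+i[y_{j+1},y_j]$ consist of central points and $|x_{j+1}-x_j|\le\Lambda y_{j+1}$. Join these segments by horizontal ones. Every point $\zeta$ of the resulting curve is at bounded hyperbolic distance from a central point. For the interval $J$ of that point, \eqref{eq:beurling} bounds $\dist(v,\hat J)$ by a constant times $\diam\hat J$. The Koebe theorem then gives $|\Phi(\zeta)-v|\le Cr(\zeta)$.
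\end{proof}

\section{Conclusion}\label{sec:concl}

Let $\Delta$ be a Siegel disc of bounded type with centre $z_0$, and let $\phi$ be the linearizing map from the unit disc onto $\Delta$. We conjugate $f$ by $z\mapsto1/(z-z_0)$. In the new coordinate we take $H=1$ and $\Phi(\zeta)=\phi(e^{2\pi i\zeta})$. Then $\Gamma_0$ is the boundary of $\Delta$ in the sphere, and (H1) holds with any point $p_0\notin\overline\Delta$. Such a point exists if the original disc is bounded. It also exists if $f$ is transcendental entire, because then $f^{-1}(\Delta)$ has a component other than $\Delta$.

\begin{proof}[Proof of Theorem A and Corollary A']
Let $S'=\emptyset$. Let $S$ consist of the images of the critical points in $\bd\Delta$, and let $d$ be the largest local degree of $f$ on $\bd\Delta$.

The closure $Z$ of the image of $\Phi$ is a compact subset of the domain of $f$, and all critical points in $Z$ lie in $\bd\Delta$. Each $z\in Z$ has a neighbourhood that $f$ maps properly onto a round disc about $f(z)$, with degree at most $d$ and with no critical point except possibly $z$. Cover $Z$ by finitely many of the parts of these neighbourhoods that correspond to the concentric discs of half the radius. Then (H2) holds for any $\eta$ smaller than all these half-radii.

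Since $S'$ is empty, alternative (a) of Proposition~\ref{prop:dich} holds. So $\bd\Delta$ is the image of a circle under a $K_0$-quasiconformal embedding of a surrounding annulus. Such a curve is a quasicircle \cite[Section~II.8]{LV}. By Astala's theorem \cite{As}, its dimension is at most $2K_0/(K_0+1)$. The constant $K_0$ depends only on $b$, $d$ and $\#S$, which proves Theorem~A.

A Siegel disc of bounded type that is compactly contained in the domain of the map has a critical point on its boundary \cite{GS}. If the boundary of such a disc is a quasicircle and contains a critical point, then its dimension is greater than $1$ \cite{GJ}. This gives Corollary~A'.
\end{proof}

\begin{rem*}
The same proof applies to a boundary component of a bounded invariant Herman ring of a meromorphic map. We let $\Phi$ parametrize a thin collar of this component, and we move a point of the ring away from the collar to $\infty$. For $p_0$ we take a distant point in the case of the outer component. For the inner one we take a pole enclosed by the ring; it exists by the maximum principle and is not in the closure of the ring.
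\end{rem*}

\begin{proof}[Proof of Theorem B and Corollary B']
Let $S$ be the image, in the new coordinate, of the set consisting of $\infty$ and the singular values other than $z_0$. Let $S'\subset S$ correspond to $\infty$ and the wild values. Let $d$ bound the local degrees at the preimages of the remaining singular values, and let $\eta$ be smaller than the distance between any two points of $S$.

A domain $D$ as in (H2) contains at most one point of $S$, and this point is not wild. The map $f$ is a covering over the rest of $D$. A component of infinite degree would make that point an asymptotic value, so (H2) holds.

If $\Delta$ is unbounded, then $\Gamma_0$ meets $S'$, and alternative (b) of Proposition~\ref{prop:dich} holds. By \eqref{eq:r0}, we obtain points $\Phi(\zeta_n)$ converging to some $v\in S'\cap\Gamma_0$, such that $\Delta$ contains the disc of radius $|\Phi(\zeta_n)-v|/(4C_0)$ about $\Phi(\zeta_n)$. In the original coordinate this is the conclusion of Theorem~B.

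In Corollary~B', the map $f^p$ has finitely many singular values and bounded local degrees. Its wild values are therefore its asymptotic values, and the first alternative of Theorem~B is excluded by assumption. The second one would make $f$ injective on discs $\D(z_n,c|z_n|)$ with $z_n\to\infty$. This is impossible if $f$ is periodic. If $f'=Pe^Q$, it would give $|z_nf''(z_n)/f'(z_n)|\le4/c$, whereas $z(Q'+P'/P)\to\infty$ as $z\to\infty$. So $\Delta$ is bounded, and Theorem~A applies.
\end{proof}

\begin{proof}[Proof of Theorem C]
We use the sets from the previous proof. Here $S=S'=\{v,v'\}$, where $v$ corresponds to $0$ and $v'$ to $\infty$. The map has no critical points, so $\Delta$ is unbounded by \cite{GS}, and $v'\in\Gamma_0$. Since $f$ is injective on $\Delta$, the original disc contains no round disc of radius greater than $\pi$. Together with \eqref{eq:r0}, this implies \eqref{eq:thin}. Thus Proposition~\ref{prop:access} applies.

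Return to the original coordinate, and define $\Phi$ and $r$ there by the same formulas. The change of coordinate is bi-Lipschitz near $0$. So there is a curve along which $\Im\zeta\to0$, $\Phi(\zeta)\to0$ and $|\Phi(\zeta)|\le Cr(\zeta)$. Differentiating $\Phi(\zeta)=f(\Phi(\zeta-\theta))$ and using $f'=f$, we get
\[
r(\zeta-\theta)=\frac{r(\zeta)}{|\Phi(\zeta)|}\ge\frac1C
\]
on this curve. Hence $\Delta$ contains the disc of radius $1/(4C)$ about each of the points $\Phi(\zeta-\theta)$. Their images under $f$ tend to $0$, so their real parts tend to $-\infty$. The curves $\Phi(\zeta)$ and $\Phi(\zeta-\theta)$ give the required accesses to $0$ and $\infty$.
\end{proof}

\end{document}
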